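\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\re}{Re}

\title[The dimension of solenoidal attractors]{A short proof of the dichotomy for the dimension of solenoidal attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the skew product
$$T(x,y)=(bx \bmod 1,\ \gamma y+\phi(x)),\qquad (x,y)\in[0,1)\times\C,$$
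with $b\ge2$ an integer, $0<|\gamma|<1$, and $\phi$ real analytic of period one. Ren proved that if $\arg\gamma\notin\pi\mathbb{Q}$, then the attractor of $T$ is an analytic graph or has Hausdorff dimension $\min\{3,1+\frac{\log b}{\log 1/|\gamma|}\}$. For the other $\gamma$ he obtained a lower bound. We give a short elementary proof, based on a covering argument, Chebyshev's inequality and integration by parts. It determines the dimension for every $\gamma$. It also shows that, outside the graph case, the SRB measure is absolutely continuous whenever $T$ expands volume.
\end{abstract}

\maketitle

\section{Introduction}

A solenoidal attractor is a union of curves, and its dimension is governed by how much these curves overlap. This paper concerns the attractors of the maps
\begin{equation}\label{eq:T}
T:[0,1)\times\C\to[0,1)\times\C,\qquad T(x,y)=(bx \bmod 1,\ \gamma y+\phi(x)).
\end{equation}
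Throughout, $b\ge2$ is an integer, $\gamma\in\C$ satisfies $0<|\gamma|<1$, and $\phi:\R\to\R$ is real analytic and $\Z$-periodic. Let $\mathbf{B}\subset\C$ be the closed disc of radius $R=\|\phi\|_\infty/(1-|\gamma|)$ about $0$. The \emph{solenoidal attractor} of $T$ is
$$K=K^\phi_{b,\gamma}=\bigcap_{n\ge0}T^n\big([0,1)\times\mathbf{B}\big).$$

\medskip
{\bf Historical remarks.}
For $\gamma\in(1/b,1)$ and real fibres, Tsujii \cite{Tsujii} proved that the SRB measure is absolutely continuous under a transversality condition, which holds for generic $C^2$ functions $\phi$. Avila, Gou\"ezel and Tsujii \cite{AGT} studied the smoothness of its density. Galli, Passaglia and Ulliana \cite{GPU} recently extended this approach to arbitrary linear contractions of $\R^d$. They obtain the dimension under a \emph{derivative dispersion condition}, and they show that almost every smooth $\phi$ satisfies it.

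Results for \emph{every} analytic $\phi$ came from entropy methods. Following the work of Ren and Shen \cite{RS} on Weierstrass-type functions, Ren treated $\gamma\in(0,1)$ in \cite{Ren1} and complex $\gamma$ in \cite{Ren2}. The proof in \cite{Ren2} builds on \cite{Ren1}. It uses Ledrappier--Young theory, dimension conservation, entropy porosity, exponential separation, and Hochman's inverse theorem in the plane \cite{Hochman}. Further results on Weierstrass-type functions are in \cite{RS2,LPTX,Liu}. For general analytic skew products with real fibres, Leclerc and Ren \cite{LR} proved polynomial Fourier decay without assuming transversality. They ask whether volume expansion forces absolute continuity when the attractor is not a graph.

\medskip
{\bf Main findings.}
We show that Tsujii's method applies to every analytic $\phi$ outside the graph case, once a small proportion of the inverse branches has been discarded. None of the entropy tools above is then needed. Put
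$$D=\frac{\log b}{\log 1/|\gamma|},\qquad
V=\begin{cases}\R&\text{if }\gamma\in\R,\\ \C&\text{if }\gamma\notin\R,\end{cases}\qquad d=\dim_\R V.$$

\begin{mainthm}
For $b$, $\gamma$ and $\phi$ as above, exactly one of the following is true:
\begin{enumerate}
\item[(i)] $K^\phi_{b,\gamma}$ is the graph of a real analytic function;
\item[(ii)] $\dim_H K^\phi_{b,\gamma}=1+\min\{d,D\}$.
\end{enumerate}
If $b$ and a non-constant $\phi$ are fixed, then {\rm(i)} occurs for only finitely many $\gamma$.
\end{mainthm}

This contains the Main Theorem of \cite{Ren2}. Indeed, write $\gamma=|\gamma|e^{2\pi i\Delta}$. If $\Delta\notin\mathbb{Q}$, then $d=2$ and (ii) is the formula $\min\{3,1+D\}$ of \cite{Ren2}. If $\Delta\in\mathbb{Q}$, then (ii) replaces the lower bound $\min\{2,1+D\}$ of \cite{Ren2} by the exact value. The only results quoted in the proof are three textbook facts on energies and Hausdorff measures, stated in Sect.~\ref{sub:main}.

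\medskip
{\bf Organization.}
In Sect.~\ref{sec:2} we state Theorem A, a Fourier decay estimate, and deduce the Main Theorem from it. Sect.~\ref{sec:trans} selects the inverse branches to be kept, and Sect.~\ref{sec:A} proves Theorem A. Sect.~\ref{sec:SRB}, which is not needed for the Main Theorem, treats the SRB measure.

\section{Theorem A and proof of Main Theorem}\label{sec:2}

In this section we describe $K$ as a union of graphs and decide when these graphs coincide. We then reduce the Main Theorem to Theorem A.

\subsection{Expression of $K^\phi_{b,\gamma}$}
Let $\Lambda=\{0,\dots,b-1\}$ and $\Sigma=\Lambda^{\{1,2,\dots\}}$, and let $\nu$ be the uniform product measure on $\Sigma$. We write $\bj_n=j_1\dots j_n$ for the first $n$ digits of a word $\bj$. For $x\in\R$, $\bw\in\Lambda^n$ and $\bj\in\Sigma$ put
$$\bw(x)=\frac{x+w_1+w_2b+\dots+w_nb^{n-1}}{b^n},\qquad
S(x,\bj)=\sum_{n\ge1}\gamma^{n-1}\phi(\bj_n(x))\in V.$$
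Since $\phi$ extends to a bounded holomorphic function on a strip, each $S(\cdot,\bj)$ is real analytic on $\R$. Every $x$-derivative of $S$ is bounded and continuous on $\R\times\Sigma$. From $(\bw\bv)(x)=\bv(\bw(x))$ we get, for $\bw\in\Lambda^n$ and $\bi,\bj\in\Sigma$,
\begin{equation}\label{eq:S}
S(x,\bw\bi)-S(x,\bw\bj)=\gamma^n\big(S(\bw(x),\bi)-S(\bw(x),\bj)\big).
\end{equation}
The fibre of $T^n([0,1)\times\mathbf{B})$ over $x$ is the union over $\bw\in\Lambda^n$ of the discs $\sum_{k=1}^n\gamma^{k-1}\phi(\bw_k(x))+\gamma^n\mathbf{B}$. It contains the compact set $S(x,\Sigma)$ and lies within distance $2R|\gamma|^n$ of it. Hence
\begin{equation}\label{eq:K}
K=\{(x,S(x,\bj)):x\in[0,1),\ \bj\in\Sigma\}.
\end{equation}
By \eqref{eq:S}, $K$ lies within distance $2R|\gamma|^n$ of $b^n$ uniformly Lipschitz graphs. So it is covered by $O(b^n|\gamma|^{-n})$ balls of radius $|\gamma|^n$. As $K\subset[0,1)\times V$, we obtain
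\begin{equation}\label{eq:upper}
\dim_HK\le\overline{\dim}_BK\le1+\min\{d,D\}.
\end{equation}

\subsection{The degenerate case}
Let $U=\{u\in V:|u|=1\}$. We use a directional form of the condition (H) of \cite{RS,Ren2}.

\begin{definition}
The \emph{condition $(H^*)$} holds if $\re\big(u(S(\cdot,\bi)-S(\cdot,\bj))\big)$ is non-constant on $\R$ for all $u\in U$ and all $\bi,\bj\in\Sigma$ with $i_1\ne j_1$.
\end{definition}

Write $\e(t)=e^{2\pi it}$ and $\phi(x)=\sum_{k\in\Z}c_k\e(kx)$. For integers $q$ with $b\nmid q$ put
$$a_q=a_q(\gamma)=\sum_{l\ge0}\gamma^lc_{b^lq}.$$
Sums of this kind are a known test for degeneracy, see \cite{KMY,RS2,Liu}.

\begin{lemma}\label{lem:dich}
If all $a_q$ vanish, then $S(x,\bj)$ does not depend on $\bj$. Otherwise $(H^*)$ holds.
\end{lemma}

\begin{proof}
Expand $S(x,\bj)=\sum_{n,k}\gamma^{n-1}c_k\e(k\bj_n(x))$. The terms with $b^n\mid k$ do not depend on $\bj$. In the other terms $k=b^lq$ and $n=l+r$ with $b\nmid q$ and $r\ge1$, and then $\e(k\bj_n(x))=\e(q\bj_r(x))$. Therefore
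$$S(x,\bi)-S(x,\bj)=\sum_{r\ge1}\sum_{b\nmid q}\gamma^{r-1}a_q\,t_{q,r}\,\e(qx/b^r),$$
where $t_{q,r}=\e(q\bi_r(0))-\e(q\bj_r(0))$. This proves the first assertion.

Now fix $q$ with $a_q\ne0$, and let $i_1\neq j_1$ and $u\in U$. The series above converges absolutely, and its frequencies are distinct and non-zero. So for $f=2\re\big(u(S(\cdot,\bi)-S(\cdot,\bj))\big)$ we have
$$\lim_{X\to\infty}\frac1X\int_0^Xf(x)\,\e(-qx/b^r)\,dx
=\big(u\gamma^{r-1}a_q+\overline{u\gamma^{r-1}a_{-q}}\,\big)\,t_{q,r}.$$
If $f$ were constant, this would vanish for every $r$.

If $\gamma$ is real, the first factor equals $2u\gamma^{r-1}a_q\ne0$. If $\gamma$ is not real, it cannot vanish for two consecutive values of $r$, since that would give $a_q(\gamma-\bar\gamma)=0$. The second factor vanishes only if $b^r\mid qN$, where $N=\sum_{k\le r}(i_k-j_k)b^{k-1}$. Since $b\nmid N$, some prime $p$ divides $b$ to a higher power than it divides $N$, and then $b^r\mid qN$ forces $p^r\mid q$. So $t_{q,r}\ne0$ once $2^r>|q|$. Hence $f$ is not constant.
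\end{proof}

\subsection{Theorem A}
For a Borel probability measure $\eta$ on $\Sigma$, let $\eta_x$ be its image under $S(x,\cdot)$, and put
$$\widehat{\eta}_x(\xi)=\int\e\big(\re(\xi S(x,\bj))\big)\,d\eta(\bj),\qquad\xi\in V.$$
Up to a reflection of $V$, this is the Fourier transform of $\eta_x$.

\begin{thmA}
Assume $(H^*)$ and let $0<s<D$. Then there are a Borel probability measure $\eta$ on $\Sigma$ and a constant $C$ such that
\begin{equation}\label{eq:decay}
\int_0^1|\widehat\eta_x(\xi)|^2\,dx\le C|\xi|^{-s}\qquad\text{for all }\xi\in V\setminus\{0\}.
\end{equation}
\end{thmA}

{\bf Explanations of Theorem A.}
Fix the direction $u$ of $\xi$. Two branches contribute almost orthogonally to \eqref{eq:decay} unless their projections $\re(uS)$ have nearly equal slopes. So we must bound the number of branches with nearly equal slopes. This reduction is Tsujii's \cite{Tsujii}, and Lemma \ref{lem:step} is a simple version of the inequalities in \cite{Tsujii,AGT,GPU}.

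The slopes form a solenoid with contraction $|\gamma|/b$. This solenoid is \emph{thin} for every $\gamma$: its $b^n$ strands have total width $O(|\gamma|^n)$. For this reason a given curve has the same slope as a curve with another first digit only on a null set (Lemma \ref{lem:null}). The count is related to those used for crossings of thin solenoids under a transversality assumption \cite{Simon,HS,MPR}. Here we apply it to all derivatives, and analyticity takes the place of that assumption.

The null set depends on $u$. However, the dynamics only rotates $u$, so finitely many initial directions approximate all the others for all time. The law of large numbers then gives one large set of words that is good in every direction (Theorem \ref{thm:words}), and $\eta$ is built from these words.

\subsection{Proof of Main Theorem}\label{sub:main}
For $E\subset[0,1)\times V$ let $E_x=\{y:(x,y)\in E\}$. Let $0<t<d$, let $\mu$ be a compactly supported probability measure on $V$, and put $I_t(\mu)=\iint|y-z|^{-t}d\mu(y)d\mu(z)$. We use the following facts from \cite[Lemma 12.12, Theorems 8.7 and 7.7]{Mattila}.
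\begin{enumerate}
\item[(F.1)] $I_t(\mu)=c_{t,d}\int_V|\xi|^{t-d}|\widehat\mu(\xi)|^2d\xi$.
\item[(F.2)] If $I_t(\mu)<\infty$, then $\mu$ vanishes on Borel sets of zero $\mathcal H^t$-measure.
\item[(F.3)] If $\mathcal H^{1+t}(E)=0$, then $\mathcal H^t(E_x)=0$ for Lebesgue-a.e.\ $x$.
\end{enumerate}

\begin{lemma}\label{lem:energy}
Suppose $\eta$ satisfies \eqref{eq:decay}. If $E\subset[0,1)\times V$ is Borel and $\dim_HE<1+\min\{d,s\}$, then $\eta_x(E_x)=0$ for a.e.\ $x$.
\end{lemma}

\begin{proof}
Choose $0<t<\min\{d,s\}$ with $\dim_HE<1+t$. By (F.1), \eqref{eq:decay} and $|\widehat\eta_x|\le1$, we have $\int_0^1I_t(\eta_x)\,dx<\infty$. Now apply (F.3) and (F.2).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If all $a_q$ vanish, then (i) holds by Lemma \ref{lem:dich} and \eqref{eq:K}. Otherwise $(H^*)$ holds. Let $0<s<D$ and take $\eta$ from Theorem A. Since $\eta_x(K_x)=1$ for every $x\in[0,1)$, Lemma \ref{lem:energy} gives $\dim_HK\ge1+\min\{d,s\}$. Letting $s\to D$ and using \eqref{eq:upper}, we get (ii). The alternatives exclude each other, because an analytic graph has dimension $1$ and $D>0$.

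Thus (i) holds exactly when all $a_q(\gamma)$ vanish. For the last assertion we argue as in \cite{Liu}. The $c_k$ decay exponentially, so each $a_q$ is an entire function of $\gamma$. If $\phi$ is non-constant, some $a_q$ is not identically zero, and it has finitely many zeros in the unit disc.
\end{proof}

\section{Transversality}\label{sec:trans}

In this section and the next we assume $(H^*)$. Put
$$\lambda=|\gamma|/b,\qquad\rho=\gamma/|\gamma|\in U,\qquad J=[-4,4].$$
Note that $\bw(J)\subset[-3,3]$ for every non-empty word $\bw$. For $u\in U$ define the slopes
$$g_u(x,\bj)=\partial_x\re\big(uS(x,\bj)\big).$$
When a finite word $\bw$ appears in place of an element of $\Sigma$, it stands for $\bw000\dots$. Differentiating \eqref{eq:S} gives, for $\bw\in\Lambda^n$,
\begin{equation}\label{eq:g}
g_u(x,\bw\bi)-g_u(x,\bw\bj)=\lambda^n\big(g_{u\rho^n}(\bw(x),\bi)-g_{u\rho^n}(\bw(x),\bj)\big).
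\end{equation}
Hence, with $L_p=2\sup|\partial_x^{p+1}S|$,
\begin{equation}\label{eq:tail}
\big|\partial_x^pg_u(x,\bw\bi)-\partial_x^pg_u(x,\bw\bj)\big|\le L_p\lambda^n\qquad(p,n\ge0).
\end{equation}
Write $L=L_0>0$. For a non-empty set $W\subset\Lambda^n$ let
$$N(W)=\max_{u\in U,\ x\in J,\ \bw\in W}\#\big\{\bv\in W:|g_u(x,\bv)-g_u(x,\bw)|\le4L\lambda^n\big\}.$$
The goal of this section is the following theorem.

\begin{theorem}\label{thm:words}
Let $0<\eps<1$. For every sufficiently large $n$ there is a set $G\subset\Lambda^n$ with $\#G\ge(1-\eps)b^n$ and $N(G)\le b^{\eps n}$.
\end{theorem}

\subsection{Tangencies are rare}
Define
$$\sigma_u(x,\bi)=\min_{\bj\in\Sigma,\ j_1\ne i_1}|g_u(x,\bi)-g_u(x,\bj)|.$$
This function is continuous on the compact space $U\times J\times\Sigma$, and $|\sigma_u-\sigma_{u'}|\le L|u-u'|$.

\begin{lemma}\label{lem:null}
For every $u\in U$ and $\bi\in\Sigma$, we have $\sigma_u(x,\bi)>0$ for a.e.\ $x\in[0,1]$.
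\end{lemma}

\begin{proof}
Put $f_\bj=g_u(\cdot,\bi)-g_u(\cdot,\bj)$. If $\sigma_u(x,\bi)=0$, then $f_\bj(x)=0$ for some $\bj$ with $j_1\ne i_1$. By $(H^*)$ and analyticity, this zero has finite order. So for some $p\ge0$ and some rational $\delta>0$, the point $x$ belongs to
$$E=\big\{x\in[0,1]:f_\bj^{(p)}(x)=0\text{ and }|f_\bj^{(p+1)}(x)|\ge3\delta\text{ for some }\bj\in\Sigma\big\}.$$
It suffices to show that $E\cap I$ is null for every interval $I$ with $L_{p+2}|I|\le\delta$.

Let $n$ be so large that $L_{p+1}\lambda^n\le\delta$. Take $x\in E\cap I$, a corresponding $\bj$, and $\bw=\bj_n$. By \eqref{eq:tail} and the bound $|f_\bw^{(p+2)}|\le L_{p+2}$,
$$|f_\bw^{(p)}(x)|\le L_p\lambda^n\qquad\text{and}\qquad|f_\bw^{(p+1)}|\ge\delta\ \text{ on }I.$$
For each $\bw\in\Lambda^n$, these two conditions confine $x$ to an interval of length at most $2L_p\lambda^n/\delta$. So $E\cap I$ is covered by intervals of total length at most
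$$2L_p\,b^n\lambda^n/\delta=2L_p|\gamma|^n/\delta,$$
which tends to $0$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:words}}
Put $\tau=\eps/3$.

\smallskip
\emph{Step 1: choice of constants.}
There is $\delta>0$ such that
\begin{equation}\label{eq:small}
(\Leb\times\nu)\big\{(x,\bi)\in[0,1]\times\Sigma:\sigma_u(x,\bi)\le3\delta\big\}\le\tau\qquad\text{for all }u\in U.
\end{equation}
For a single $u$, this follows from Lemma \ref{lem:null} and Fubini's theorem. After halving $\delta$ it holds for all nearby directions too, by the Lipschitz bound in $u$. Compactness of $U$ then gives a common $\delta$.

By uniform continuity, choose $m\ge1$ such that $8L\lambda^m\le\delta$ and
\begin{equation}\label{eq:uc}
|\sigma_u(x,\bi)-\sigma_{u'}(x',\bi')|\le\delta
\quad\text{if }|u-u'|,\,|x-x'|\le4b^{-m}\text{ and }\bi_m=\bi'_m.
\end{equation}
Here $u,u'\in U$ and $x,x'\in J$. Fix a finite $b^{-m}$-dense set $U_0\subset U$. None of these choices depends on $n$.

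\smallskip
\emph{Step 2: definition of $G$.}
For $\bw\in\Lambda^n$ and $m\le k\le n-m$, let
$$\bw^-=w_{k-m+1}\dots w_k,\qquad\bw^+=w_{k+1}\dots w_{k+m}.$$
Call $k$ \emph{$u$-bad for $\bw$} if $\sigma_{u\rho^k}(\bw^-(0),\bw^+)\le2\delta$. Let $G$ be the set of words that have at most $2\tau n$ $u$-bad indices for each $u\in U_0$.

Choose $\bw\in\Lambda^n$, $x\in[0,1]$ and $\bj\in\Sigma$ independently and uniformly. Then $(\bw^-(x),\bw^+\bj)$ has law $\Leb\times\nu$. If $k$ is $u$-bad, then $\sigma_{u\rho^k}(\bw^-(x),\bw^+\bj)\le3\delta$ by \eqref{eq:uc}. So by \eqref{eq:small}, $k$ is $u$-bad with probability at most $\tau$. These events are independent for indices at distance at least $2m$. The number of $u$-bad indices thus has mean at most $\tau n$ and variance at most $4mn$. By Chebyshev's inequality,
$$1-\frac{\#G}{b^n}\le\#U_0\cdot\frac{4m}{\tau^2n}\le\eps$$
for large $n$.

\smallskip
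\emph{Step 3: the bound on $N(G)$.}
Fix $u\in U$ and $x\in J$, and take $u_0\in U_0$ with $|u-u_0|\le b^{-m}$. Let $F\subset G$ be a non-empty set on which $g_u(x,\cdot)$ varies by at most $8L\lambda^n$. It suffices to show that $\#F\le b^{\eps n}$.

Suppose that $\bw,\bv\in F$ first differ at position $k+1$, where $m\le k\le n-m$. By \eqref{eq:g},
$$\sigma_{u\rho^k}\big(\bw_k(x),\,w_{k+1}\dots w_n\big)\le8L\lambda^{n-k}\le\delta.$$
We have $\bw_k(x)=\bw^-(y)$ with $y=\bw_{k-m}(x)\in J$, so $|\bw_k(x)-\bw^-(0)|\le4b^{-m}$. Also $|u\rho^k-u_0\rho^k|\le b^{-m}$. By \eqref{eq:uc}, $k$ is $u_0$-bad for $\bw$.

Consider the tree of prefixes of words of $F$. We have shown that each path from the root to a leaf contains at most $2\tau n+2m$ vertices with more than one child. This is at most $\eps n$ for large $n$. A walk from the root that picks a child uniformly at each step therefore reaches each leaf with probability at least $b^{-\eps n}$. Hence $\#F\le b^{\eps n}$. \qed

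\section{The proof of Theorem A}\label{sec:A}

We first estimate the effect of prefixing one block of digits, and then iterate. Fix a smooth even function $\chi:\R\to[0,1]$ that equals $1$ on $[-3,3]$ and is supported in $J$. Put
$$A_\eta(\xi)=\int_\R\chi(x)\,|\widehat\eta_x(\xi)|^2\,dx\le8.$$
For a non-empty set $W\subset\Lambda^n$, let $W\eta$ be the law of $\bw\bj$, where $\bw$ is uniform in $W$ and $\bj$ is independent with law $\eta$. Put
$$\kappa(W)=\frac{9\,b^nN(W)}{(\#W)^2}.$$

\begin{lemma}\label{lem:step}
For all integers $n,M\ge1$ there is a constant $C$ such that
$$A_{W\eta}(\xi)\le\kappa(W)\,A_\eta(\gamma^n\xi)+C|\xi|^{-M}$$
for every non-empty $W\subset\Lambda^n$, every $\eta$ and every $\xi\in V\setminus\{0\}$.
\end{lemma}

\begin{proof}
Write $\xi=|\xi|u$. For $\bv,\bw\in W$ put
$$Z_\bw(x)=\int\e\big(\re(\xi S(x,\bw\bj))\big)\,d\eta(\bj),\qquad
\psi_{\bv,\bw}(x)=\chi\Big(\frac{g_u(x,\bv)-g_u(x,\bw)}{L\lambda^n}\Big).$$
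Then
$$(\#W)^2A_{W\eta}(\xi)=\sum_{\bv,\bw}\int\chi\,\psi_{\bv,\bw}\,Z_\bv\overline{Z_\bw}\,dx
+\sum_{\bv,\bw}\int\chi\,(1-\psi_{\bv,\bw})\,Z_\bv\overline{Z_\bw}\,dx.$$

Each term of the second sum is an average over $\bi,\bj\in\Sigma$ of the integrals
$$\int\chi\,(1-\psi_{\bv,\bw})\,\e(|\xi|h)\,dx,\qquad h(x)=\re\big(u(S(x,\bv\bi)-S(x,\bw\bj))\big).$$
On the support of $1-\psi_{\bv,\bw}$ we have $|g_u(x,\bv)-g_u(x,\bw)|\ge3L\lambda^n$, so $|h'|\ge L\lambda^n$ there by \eqref{eq:tail}. The derivatives of $h$ and $\psi_{\bv,\bw}$ of each order are bounded independently of $u$, $\bi$ and $\bj$. Integrating by parts $M$ times shows that the second sum is $O_{n,M}(|\xi|^{-M})$.

In the first sum, $\psi_{\bv,\bw}=\psi_{\bw,\bv}$ and $\sum_\bv\psi_{\bv,\bw}\le N(W)$ on $J$. Since $2|Z_\bv Z_\bw|\le|Z_\bv|^2+|Z_\bw|^2$, its modulus is at most $N(W)\sum_\bw\int_J|Z_\bw|^2dx$. By \eqref{eq:S}, $|Z_\bw(x)|=|\widehat\eta_{\bw(x)}(\gamma^n\xi)|$. The intervals $\bw(J)$ lie in $[-3,3]$, and no point belongs to more than nine of them. Hence
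$$\sum_\bw\int_J|Z_\bw|^2dx=b^n\sum_\bw\int_{\bw(J)}|\widehat\eta_y(\gamma^n\xi)|^2dy\le9\,b^nA_\eta(\gamma^n\xi).$$
This proves the lemma.
\end{proof}

\begin{proof}[The proof of Theorem A]
Let $\eps=(1-s/D)/2<1/2$, so that $|\gamma|^s=b^{2\eps-1}$. Take $G\subset\Lambda^n$ from Theorem \ref{thm:words}, with $n$ so large that $b^{\eps n}\ge72$. Then
$$\kappa(G)\le36\,b^{(\eps-1)n}\le\tfrac12|\gamma|^{sn}.$$
Let $\eta$ be the law of a concatenation of independent uniform words from $G$, so that $G\eta=\eta$. Put $B(\xi)=|\xi|^sA_\eta(\xi)$. Lemma \ref{lem:step} with $M\ge s$ gives
$$B(\xi)\le\tfrac12B(\gamma^n\xi)+C\qquad\text{for }|\xi|\ge1.$$
Since $B(\xi)\le8$ for $|\xi|\le1$, iteration gives $B\le8+2C$ on $V$. This implies \eqref{eq:decay}.
\end{proof}

\section{The SRB measure}\label{sec:SRB}

The SRB measure $\omega$ of $T$ is the image of $\Leb\times\nu$ under $(x,\bj)\mapsto(x,S(x,\bj))$. Since $G$ contains most words, the argument above also applies to $\omega$. The first part of the next theorem contains \cite[Theorem A]{Ren2}. For real $\gamma$, the second part answers the question of \cite{LR} within the family \eqref{eq:T}.

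\begin{thmB}
Suppose that $K$ is not an analytic graph. Then $\omega$ is exact dimensional of dimension $1+\min\{d,D\}$. If $b|\gamma|^d>1$, then $\omega$ is absolutely continuous with respect to Lebesgue measure on $[0,1)\times V$.
\end{thmB}

\begin{proof}
By Lemma \ref{lem:dich}, $(H^*)$ holds. Let $0<s<D$ and $\eps=(1-s/D)/4$. Take $G\subset\Lambda^n$ from Theorem \ref{thm:words}, with $b^{\eps n}>36$. Let $W_1,W_2,\dots$ be independent random subsets of $\Lambda^n$. Each equals $G$ with probability $\#G/b^n$, and equals $\{\bw\}$ with probability $b^{-n}$ for every $\bw\notin G$. Given these sets, let $\eta^k$ be the law of a concatenation of independent uniform words from $W_{k+1},W_{k+2},\dots$. Then $\eta^k=W_{k+1}\eta^{k+1}$ and $\nu=\mathbb{E}\,\eta^0$. Thus for Borel sets $E$,
\begin{equation}\label{eq:mix}
\omega(E)=\mathbb{E}\int_0^1\eta^0_x(E_x)\,dx.
\end{equation}

We have $\kappa(G)\le36\,b^{(\eps-1)n}$ and $\kappa(\{\bw\})=9b^n$, and $W_1\ne G$ with probability at most $\eps$. Hence
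$$\mathbb{E}\log_b\kappa(W_1)\le\log_b36+(3\eps-1)n<(4\eps-1)n=\log_b|\gamma|^{sn}.$$
By the strong law of large numbers, there is almost surely a finite $C'$ with $\kappa(W_1)\cdots\kappa(W_k)\le C'|\gamma|^{snk}$ for all $k\ge0$. Given $\xi\ne0$, let $l\ge0$ be least with $|\gamma^{nl}\xi|\le1$. Applying Lemma \ref{lem:step} $l$ times, with $M>s$, gives
$$|\xi|^sA_{\eta^0}(\xi)\le C'\Big(8+C\sum_{0\le k<l}|\gamma^{nk}\xi|^{s-M}\Big)\le C'\Big(8+\frac{C}{1-|\gamma|^{n(M-s)}}\Big).$$
So $\eta^0$ almost surely satisfies \eqref{eq:decay}.

By Lemma \ref{lem:energy} and \eqref{eq:mix}, and since $s<D$ is arbitrary, $\omega$ vanishes on Borel sets of dimension less than $1+\min\{d,D\}$. Equivalently, its lower local dimension is almost everywhere at least this number. Its upper local dimension is almost everywhere at most $\overline{\dim}_BK$. (For these two standard facts see \cite[Chapter 10]{Falconer}.) With \eqref{eq:upper}, this proves the first assertion.

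If $b|\gamma|^d>1$, then $D>d$ and we may take $s>d$. By \eqref{eq:decay} and Plancherel's theorem, almost surely $\eta^0_x$ has an $L^2$ density for a.e.\ $x$. By \eqref{eq:mix} and Fubini's theorem, $\omega$ vanishes on Lebesgue null sets.
\end{proof}

\end{document}
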